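\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=red,linkcolor=red]{hyperref}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newcommand{\dbar}{\overline{\partial}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Heat kernels and Tian's partial $C^0$-estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bergman kernel, partial $C^0$-estimate, heat kernel, entropy}

\begin{abstract}
We give a short proof of Tian's partial $C^0$-estimate under a lower bound for the Ricci curvature, in every dimension. The peak section is obtained by dividing the heat kernel of the line bundle by the square root of the scalar heat kernel. The proof uses no Ricci flow, no Gromov--Hausdorff limits and no compactness argument.
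\end{abstract}

\maketitle

\section{Introduction}

By the solution of the Yau--Tian--Donaldson conjecture \cite{CDS,T4}, the existence of a K\"ahler--Einstein metric on a Fano manifold is decided by an algebraic stability condition. In Tian's approach to this problem, one passes from metrics to algebraic geometry by means of a uniform lower bound for Bergman kernels, called the partial $C^0$-estimate. The aim of this paper is to derive that bound from classical facts about the linear heat equation.

Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $m$, and let $L$ be a Hermitian holomorphic line bundle with curvature form $\omega$. We call $(M,L,\omega)$ a polarized manifold. Its Bergman kernels are
\[
\rho_{\omega,l}(x)=\sum_i|S_i(x)|^2=\max\{|S(x)|^2: S\in H^0(M,L^l),\ \|S\|_{L^2}\le 1\},
\]
where $\{S_i\}$ is an orthonormal basis of $H^0(M,L^l)$. For a Fano manifold with $[\omega]=2\pi c_1(M)$ we take $L=K_M^{-1}$. The following estimate goes back to a conjecture of Tian \cite{T3}.

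\begin{theorem}\label{fano}
Let $(M,\omega)$ be a Fano manifold of complex dimension $m$ with $[\omega]=2\pi c_1(M)$, $\Ric(\omega)\ge R_0\omega$ and $\Vol(M,\omega)\ge V_0$, where $R_0,V_0>0$. There are an integer $l_0\ge1$ and a constant $c>0$, depending only on $m,R_0,V_0$, such that
\[
\rho_{\omega,l}\ge c\,l^m\qquad\text{for } l=l_0,\,2l_0,\,3l_0,\dots
\]
\end{theorem}

For $m=2,3$ this contains the main theorem of Jiang \cite[Theorem 1.5]{J}, with the same dependence of the constants. We deduce it from a more general statement.

\begin{theorem}\label{general}
Let $(M,L,\omega)$ be a polarized manifold with $\Ric(\omega)\ge-\frac12\omega$ and $\Vol(B(x,1))\ge\kappa>0$ for all $x\in M$. Then the conclusion of Theorem \ref{fano} holds, with $l_0$ and $c$ depending only on $m$ and $\kappa$.
\end{theorem}

Any other lower bound for the Ricci curvature reduces to this one on replacing $L$ by a power.

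These statements are known, and our contribution is the proof. The estimate was established by Tian for K\"ahler--Einstein surfaces \cite{T2}, by Donaldson and Sun under two-sided Ricci bounds \cite{DS}, and by Sz\'ekelyhidi along the continuity method \cite{Sz}. The conic case is treated in \cite{CDS,T4}. Jiang proved short-time estimates for the K\"ahler Ricci flow, used them to compare Bergman kernels along the flow, and then applied the regularity theory of Tian and Zhang \cite{TZ}. Chen and Wang \cite{CW} settled the Fano case in all dimensions through a compactness theory for the flow; see also Bamler \cite{Ba}. The work closest to Theorem \ref{general} is that of Liu and Sz\'ekelyhidi \cite{LS}, who treated arbitrary polarizations. From it K.~Zhang \cite{Z} obtained the growth rate $l^m$.

All of these proofs study limit spaces. The proof in \cite{LS} uses Cheeger--Colding theory to produce a tangent cone, Perelman's pseudolocality theorem to produce holomorphic charts on its almost regular part, and estimates on the singular set to produce cutoff functions. It then deals with the holonomy of $L$ and transplants a Gaussian section from the cone to $M$. A direct estimate is given in \cite{W}, under an upper bound for the sectional curvature and a lower bound for the lengths of closed geodesics.

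We shall write down the Gaussian section on $M$ itself. Let $g$ be the Riemannian metric of $\omega$, and put $\Delta=-\frac12\nabla^*\nabla$ on functions and on sections of Hermitian bundles. Let $H_t$ and $K^l_t$ be the kernels of $e^{t\Delta}$ on functions and on sections of $L^l$, $l\in\mathbb Z$. For $A\ge1$, denote by $\mathcal P(m,A)$ the class of polarized manifolds of dimension $m$ such that
\begin{equation}\label{class}
\Ric\ge-\tfrac12 g,\qquad H_t(x,y)\le At^{-m}\quad\text{for all }x,y\in M,\ 0<t\le2.
\end{equation}
Given a point $x\in M$, we set
\begin{equation}\label{defs}
\begin{gathered}
H=H_t(\cdot,x)=e^{-f},\qquad E=g-t\nabla^2f,\\
\delta(t)=\frac1t\int_0^t\!\!\int_M|E|^2H\,d\mu\,d\tau,\qquad b_l(t)=K^l_t(x,x).
\end{gathered}
\end{equation}
The tensor $E$ vanishes on Euclidean space, and more generally on a cone with vertex $x$. Throughout the paper $T\in(1,\frac32)$ is the positive root of
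\[
e^T-1=2T.
\]
Our main estimate is the following.

\begin{theorem}\label{key}
Let $(M,L,\omega)\in\mathcal P(m,A)$, $x\in M$ and $b=b_1(2T)$. Then
\[
\sqrt{\rho_{\omega,1}(x)}\ \ge\ \sqrt b\,\Big(\sqrt{b/A}-\sqrt{\delta(T)}\Big).
\]
\end{theorem}

To apply it we must replace $L$ by a bounded power for which $\delta(T)$ is small and $b$ is not. The first condition comes from the entropy formula for the heat equation. The second comes from the unit circle bundle, whose Ricci curvature is again bounded below.

\begin{remark}
Several ingredients are borrowed. Correcting an almost holomorphic peak section by H\"ormander's estimate is Tian's method \cite{T1}, and passing to a bounded power to remove holonomy is an idea of \cite{DS}. The entropy formula is Ni's \cite{Ni}, after Perelman \cite{Pe}, and its use to select almost conical scales is familiar from \cite{CJN}. Heat kernels have been used for Bergman kernel asymptotics on a fixed manifold \cite{Bo,DLM}, and so has their Fourier decomposition on the circle bundle \cite{MMZ}. What we have not found in earlier work is the identity \eqref{identity}, with its consequence Theorem \ref{key}, and the use of the circle bundle in Lemma \ref{circle}.
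\end{remark}

Notations: We write $n=2m$, $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ and $d\mu=\omega^m/m!$, so that $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$ on functions. The symbols $\nabla$ and $\nabla^2$ denote the full covariant derivative and the real Hessian. We write $P_t=e^{t\Delta}$, and $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner product.

Section \ref{secHeat} lists the classical results that we use. In Section \ref{secEnt} we estimate $\delta$, and in Section \ref{secKey} we prove Theorem \ref{key}. Section \ref{secCircle} gives the lower bound for $b$. Theorems \ref{fano} and \ref{general} are proved in Section \ref{secEnd}.

\section{Classical Estimates}\label{secHeat}

Besides the Myers, Bishop--Gromov and Laplacian comparison theorems, we need the heat kernel bounds of Cheeger--Yau and Li--Yau.

\begin{lemma}[\cite{CY,LY}]\label{LY}
On a compact Riemannian manifold of dimension $N$ with $\Ric\ge-g$, there is $C=C(N)$ such that for $0<t\le2$,
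\[
C^{-1}t^{-N/2}e^{-Cd(x,y)^2/t}\le H_t(x,y)\le \frac{C}{\Vol(B(x,\sqrt t))^{1/2}\Vol(B(y,\sqrt t))^{1/2}}.
\]
\end{lemma}

By volume comparison, a manifold as in Theorem \ref{general} therefore lies in $\mathcal P(m,A)$ for some $A=A(m,\kappa)$. From now on we assume \eqref{class}.

The next lemma is a form of Kato's inequality; compare \cite{HSU}.

\begin{lemma}\label{kato}
Let $\xi_t$, $0\le t_1\le t\le t_2$, be a smooth family of sections of a Hermitian bundle with a unitary connection. Suppose that
\[
\operatorname{Re}\langle(\partial_t-\Delta)\xi,\xi\rangle\le a|\xi|^2+F|\xi|
\]
for a constant $a\ge0$ and a continuous function $F\ge0$. Then
\[
|\xi_{t_2}|\le e^{at_2}\Big(P_{t_2-t_1}|\xi_{t_1}|+\int_{t_1}^{t_2}P_{t_2-t}F_t\,dt\Big).
\]
In particular, $|K^l_t(y,x)|\le H_t(y,x)$.
\end{lemma}

\begin{proof}
The function $v=(|\xi|^2+\epsilon)^{1/2}$ satisfies $|\nabla v|\le|\nabla\xi|$, and hence $(\partial_t-\Delta)v\le av+F$. Apply Duhamel's formula and let $\epsilon\to0$. The case $a=F=0$ gives $|P_t\xi|\le P_t|\xi|$ for every $\xi$, which is the last assertion.
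\end{proof}

Finally we recall the Bochner--Kodaira formulas (see \cite[Section 1.4]{MM}). The operator $\Box=\dbar^*\dbar+\dbar\,\dbar^*$ is given by
\begin{align*}
\Box&=-\Delta-\tfrac{ml}2 &&\text{on sections of }L^l,\\
\Box&=-\Delta-\tfrac{ml}2+l+\tfrac12\Ric=(\nabla^{0,1})^*\nabla^{0,1}+l+\Ric &&\text{on $L^l$-valued $(0,1)$-forms},
\end{align*}
and it commutes with $\dbar$. We use three consequences.

First, put $D=\partial_t-\Delta+\frac12\Ric$ on $(0,1)$-forms. Every time-dependent section $s$ of $L^l$ satisfies
\begin{equation}\label{commute}
D\,\dbar s=\dbar(\partial_t-\Delta)s-l\,\dbar s.
\end{equation}

Second, $\Box\ge\frac12$ on $L$-valued $(0,1)$-forms, so the positive eigenvalues of $\Box$ on sections of $L$ are at least $\frac12$. If $\Pi$ is the orthogonal projection onto $H^0(M,L)$, this gives H\"ormander's estimate
\begin{equation}\label{hormander}
\|\sigma-\Pi\sigma\|^2\le2\|\dbar\sigma\|^2.
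\end{equation}

Third, every $S\in H^0(M,L^l)$ satisfies
\begin{equation}\label{holo}
P_tS=e^{-mlt/2}S,\qquad |S(y)|^2\le e^{ml}K^l_2(y,y)\|S\|^2\le Ae^{ml}\|S\|^2.
\end{equation}
The pointwise bound follows from the first identity with $t=1$ and the Cauchy--Schwarz inequality.

\section{An Entropy Estimate}\label{secEnt}

In this section we show that $\delta$ is small at some controlled scale. We fix $x\in M$ and use the notation \eqref{defs}. The computation is that of \cite{Ni}.

\begin{lemma}\label{entropy}
Let $I(t)=\int_M|\nabla f|^2H\,d\mu$. Then $tI(t)\le3n$ for $0<t\le2$, and
\[
\int_0^2\delta(t)\,\frac{dt}t\le C(m,A).
\]
\end{lemma}

\begin{proof}
Put $\mathcal N(t)=\int_MfH\,d\mu-m\log t$. Integration by parts and Bochner's formula give
\begin{gather*}
I=\int_M(\tr\nabla^2f)H\,d\mu,\qquad 2\mathcal N'=I-\frac nt,\\
I'=-\int_M\big(|\nabla^2f|^2+\Ric(\nabla f,\nabla f)\big)H\,d\mu.
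\end{gather*}
Thus $I'\le-I^2/n+I/2$. As $H$ is not constant, $I>0$, and we get $(e^{t/2}/I)'\ge1/n$. Hence $tI\le ne^{t/2}\le3n$. It follows that
\[
\int_M|E|^2H\,d\mu=n-2tI+t^2\int_M|\nabla^2f|^2H\,d\mu\le(nt-t^2I)'+2nt.
\]
Since $t^2I\to0$ as $t\to0$, we can integrate from $0$ and divide by $t^2$ to obtain
\[
\frac{\delta(t)}t\le\frac nt-I+n=-2\mathcal N'+n.
\]

It remains to bound $\mathcal N$ on $(0,2]$. By \eqref{class}, $\mathcal N\ge-\log A$. Let $r=d(x,\cdot)$. Laplacian comparison gives $\Delta r^2\le C(m)(1+r^2)$ in the sense of distributions, so $\int_Mr^2H\,d\mu\le C(m)t$ by Gronwall's inequality. By Lemma \ref{LY} we have $f-m\log t\le C(m)(1+r^2/t)$. Therefore $\mathcal N\le C(m)$.
\end{proof}

\begin{corollary}\label{scale}
For every $\epsilon>0$ there is a positive integer $k\le k_0(m,A,\epsilon)$ such that
\[
\delta\Big(\frac T{jk}\Big)\le j\epsilon\qquad\text{for all }j\ge1.
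\]
\end{corollary}

\begin{proof}
By definition $t\delta(t)$ is nondecreasing, so it suffices to treat $j=1$. For the same reason, when $k\ge2$,
\[
\int_{T/k}^{T/(k-1)}\delta(t)\,\frac{dt}t\ \ge\ \frac Tk\,\delta\Big(\frac Tk\Big)\int_{T/k}^{T/(k-1)}\frac{dt}{t^2}=\frac1k\,\delta\Big(\frac Tk\Big).
\]
Hence $\sum_{k\ge2}\delta(T/k)/k\le C(m,A)$. Any $k_0$ with $\epsilon\sum_{k=2}^{k_0}1/k>C(m,A)$ will do.
\end{proof}

\section{Proof of Theorem \ref{key}}\label{secKey}

Choose a unit vector $v\in L_x$, and define time-dependent sections of $L$ by
\[
u=K^1_t(\cdot,x)v,\qquad w=u/H.
\]
Then $\partial_tu=\Delta u$ and $H\nabla w=\nabla u+u\,df$. By Lemma \ref{kato}, $|w|\le1$. We study the $L$-valued $(0,1)$-form
\[
\beta=(e^t-1)\,\dbar u+t\,u\,\dbar f.
\]
The coefficients are suggested by $\mathbb C^m$ with the weight $e^{-|z|^2}$. There $\dbar f=\dbar|z|^2/t$, and by Mehler's formula $u$ is a multiple of $\exp(-|z|^2/(e^t-1))$, so that $\beta=0$. In general $\beta$ solves a heat equation whose source is linear in $E$.

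\begin{lemma}\label{evolution}
Let $e_1,\dots,e_n$ be a real orthonormal frame. For $t>0$,
\begin{align}
D\beta&=H\sum_a\nabla_aw\otimes E(e_a,\cdot)^{0,1},\label{identity}\\
(\partial_t-\Delta)(H|w|^2)&=-H|\nabla w|^2.\label{energy}
\end{align}
\end{lemma}

\begin{proof}
We have $(\partial_t-\Delta)f=-\frac12|\nabla f|^2$. So \eqref{commute}, with $l=1$ and $l=0$, gives
\[
D\,\dbar u=-\dbar u,\qquad D\,\dbar f=-\sum_a(\nabla_af)\,\nabla_a\dbar f.
\]
The first equation implies $D\big((e^t-1)\dbar u\big)=\dbar u$. The second, with the product rule, implies
\[
D(u\,\dbar f)=u\,D\dbar f-\sum_a\nabla_au\otimes\nabla_a\dbar f=-H\sum_a\nabla_aw\otimes\nabla_a\dbar f.
\]
Since $\dbar u+u\,\dbar f=H\dbar w$, we obtain
\[
D\beta=H\dbar w-tH\sum_a\nabla_aw\otimes\nabla_a\dbar f.
\]
This is \eqref{identity}, because $\dbar w=\sum_a\nabla_aw\otimes g(e_a,\cdot)^{0,1}$ and $\nabla_a\dbar f=\nabla^2f(e_a,\cdot)^{0,1}$.

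Next, the heat equations for $u$ and $H$ give $(\partial_t-\Delta+\nabla_{\nabla f})w=0$. Hence
\[
(\partial_t-\Delta)(H|w|^2)=H(\partial_t-\Delta+\nabla_{\nabla f})|w|^2=-H|\nabla w|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{betabound}
At time $T$ we have
\[
\int_M\frac{|\beta_T|^2}{H_T}\,d\mu\le e^{T/2}\,T\,\delta(T).
\]
\end{lemma}

\begin{proof}
For $0<\tau<T$, Duhamel's formula and \eqref{energy} give
\[
\int_\tau^TP_{T-t}(H|\nabla w|^2)\,dt\le P_{T-\tau}(H_\tau|w_\tau|^2)\le P_{T-\tau}H_\tau=H_T.
\]
Thus, at every point of $M$,
\begin{equation}\label{pointwise}
\int_0^TP_{T-t}(H|\nabla w|^2)\,dt\le H_T.
\end{equation}
By \eqref{identity} we have $|D\beta|\le H|\nabla w||E|$. As $\frac12\Ric\ge-\frac14g$, Lemma \ref{kato} yields
\begin{equation}\label{duhamel}
|\beta_T|\le e^{T/4}\Big(P_{T-\tau}|\beta_\tau|+\int_\tau^TP_{T-t}(H|\nabla w||E|)\,dt\Big).
\end{equation}

We claim that the first term tends to zero along a sequence $\tau\to0$. From $|w|\le1$ we get $|\beta|\le CtH(|\nabla w|+|\nabla f|)$, so
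\[
\|\beta_\tau\|_{L^1}^2\le C\tau^2\Big(\int_MH_\tau|\nabla w_\tau|^2d\mu+I(\tau)\Big).
\]
Here $\tau^2I(\tau)\le3n\tau$. Integrating \eqref{pointwise} over $M$ shows that $\int_MH_\tau|\nabla w_\tau|^2d\mu$ is an integrable function of $\tau\in(0,T)$. Hence $\liminf_{\tau\to0}\|\beta_\tau\|_{L^1}=0$, and the claim follows from \eqref{class}.

Now pass to the limit in \eqref{duhamel}. The Cauchy--Schwarz inequality in space and time, followed by \eqref{pointwise}, gives
\begin{align*}
|\beta_T|^2&\le e^{T/2}\int_0^TP_{T-t}(H|\nabla w|^2)\,dt\cdot\int_0^TP_{T-t}(H|E|^2)\,dt\\
&\le e^{T/2}H_T\int_0^TP_{T-t}(H|E|^2)\,dt.
\end{align*}
Divide by $H_T$ and integrate over $M$. Since $P_{T-t}$ preserves integrals of functions, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Define
\[
\sigma=\frac{u_T}{\sqrt{H_T}},\qquad S=\Pi\sigma.
\]
Then $\|S\|^2\le\|\sigma\|^2=\int_M|w_T|^2H_T\,d\mu\le1$. Because $e^T-1=2T$,
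\[
\dbar\sigma=\frac{\dbar u_T+\frac12u_T\,\dbar f_T}{\sqrt{H_T}}=\frac{\beta_T}{2T\sqrt{H_T}}.
\]
Note that $e^{T/2}=\sqrt{1+2T}\le2T$. So \eqref{hormander} and Lemma \ref{betabound} give
\[
\|\sigma-S\|^2\le\frac{e^{T/2}}{2T}\,\delta(T)\le\delta(T).
\]

We evaluate $S$ at $x$ by pairing with $u_T$. The semigroup property gives $\|u_T\|^2=b$. Since $H_T\le A$, we have $(\sigma,u_T)\ge b/\sqrt A$. By \eqref{holo},
\[
|S(x)|\ge|(P_TS)(x)|=|(S,u_T)|\ge(\sigma,u_T)-\|\sigma-S\|\,\|u_T\|\ge\frac b{\sqrt A}-\sqrt{b\,\delta(T)}.
\]
As $\rho_{\omega,1}(x)\ge|S(x)|^2$, this proves the theorem.
\end{proof}

\section{Heat Kernel on the Circle Bundle}\label{secCircle}

We now bound $b_j$ from below for some bounded $j\ge1$. The heat kernel of the circle bundle has size at least $t^{-m-1/2}$ on the diagonal, while each Fourier mode contributes at most $At^{-m}$. So the zero mode cannot account for all of it.

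\begin{lemma}\label{circle}
There are an integer $j_0\ge1$ and a constant $c_0>0$, depending only on $m$ and $A$, such that for every $x\in M$ we have $b_j(3)\ge c_0$ for some $j\in\{1,\dots,j_0\}$.
\end{lemma}

\begin{proof}
Let $\pi:X\to M$ be the unit circle bundle of $L^{-1}$. Let $\xi$ generate the circle action with period $2\pi$, and let $\theta$ be the connection form, so that $\theta(\xi)=1$ and $d\theta=\pi^*\omega$. Give $X$ the metric $g_X=\pi^*g+\theta^2$. For a horizontal vector $Y$, identified with its projection, O'Neill's formulas \cite[Chapter 9]{Be} give
\[
\Ric_X(Y,Y)=\Ric(Y,Y)-\tfrac12|Y|^2,\qquad\Ric_X(\xi,\xi)=\tfrac m2,\qquad\Ric_X(Y,\xi)=0.
\]
The mixed term vanishes because $\omega$ is parallel. Thus $\Ric_X\ge-g_X$, and Lemma \ref{LY} applies to the heat kernel $H^X$ of $X$, with $N=2m+1$.

Sections of $L^j$ are the same as functions $F$ on $X$ with $\xi F=\sqrt{-1}\,jF$, and covariant derivatives correspond to horizontal derivatives. So $\Delta_X$ acts on these functions as $\Delta-j^2/2$. Expanding in eigenfunctions, we get for $p\in\pi^{-1}(x)$ and $0<t\le1$,
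\begin{equation}\label{fourier}
\sum_{j\in\mathbb Z}e^{-j^2t/2}\,t^mb_j(t)=2\pi t^mH^X_t(p,p)\ge c(m)\,t^{-1/2}.
\end{equation}
Complex conjugation shows that $b_{-j}=b_j$. By Lemma \ref{kato} and \eqref{class}, we have $0\le t^mb_j(t)\le A$. Choose $t_0\in(0,1]$ and then $j_0$, both depending only on $m$ and $A$, such that
\[
c(m)\,t_0^{-1/2}\ge A+4,\qquad A\sum_{j>j_0}e^{-j^2t_0/2}\le1.
\]
Then \eqref{fourier} gives $\sum_{j=1}^{j_0}b_j(t_0)\ge1$. Hence $b_j(t_0)\ge1/j_0$ for some $1\le j\le j_0$.

In terms of orthonormal eigensections of $-\Delta$ we have $b_j(t)=\sum_ie^{-\lambda_it}|\phi_i(x)|^2$ with $\lambda_i\ge0$. So $b_j$ is nonincreasing, and it is log-convex by H\"older's inequality. Write $t_0=(1-\alpha)\frac{t_0}2+3\alpha$ with $\alpha\in(0,1)$. Then
\[
\frac1{j_0}\le b_j(t_0/2)^{1-\alpha}\,b_j(3)^\alpha\le\big(2^mAt_0^{-m}\big)^{1-\alpha}\,b_j(3)^\alpha,
\]
which is the required bound.
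\end{proof}

\section{Partial $C^0$ Estimate in All Dimensions}\label{secEnd}

We first record how our quantities scale. For a positive integer $k$, mark by a tilde the objects attached to $(M,L^k,k\omega)$. Since $\tilde\Delta=\Delta/k$ and $d\tilde\mu=k^md\mu$,
\begin{equation}\label{scaling}
\begin{gathered}
\tilde H_t=k^{-m}H_{t/k},\qquad\tilde\delta(t)=\delta(t/k),\\
\tilde b_j(t)=k^{-m}b_{jk}(t/k),\qquad\rho_{k\omega,j}=k^{-m}\rho_{\omega,jk}.
\end{gathered}
\end{equation}
In particular $(M,L^k,k\omega)$ belongs to $\mathcal P(m,A)$ with the same $A$.

\begin{proof}[Proof of Theorem \ref{general}]
We prove the conclusion for every member of $\mathcal P(m,A)$, with constants depending only on $m$ and $A$. Take $j_0$ and $c_0$ from Lemma \ref{circle}, and set
\[
c_1=j_0^{-m}c_0,\qquad\epsilon=\frac{c_1}{4Aj_0}.
\]

Fix $x\in M$, and let $k\le k_0(m,A,\epsilon)$ be given by Corollary \ref{scale}. Lemma \ref{circle}, applied to $(M,L^k,k\omega)$, gives $1\le j\le j_0$ with $k^{-m}b_{jk}(3/k)\ge c_0$. Put $l=jk$. Since $2T/l\le3/k$ and $b_l$ is nonincreasing, we have
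\[
l^{-m}b_l(2T/l)\ge c_1,\qquad\delta(T/l)\le j_0\epsilon=\frac{c_1}{4A}.
\]
By \eqref{scaling}, these are the quantities $b$ and $\delta(T)$ for $(M,L^l,l\omega)$. So Theorem \ref{key} gives
\[
\rho_{\omega,l}(x)\ge\rho_{l\omega,1}(x)\ge\frac{c_1^2}{4A}=:c_2.
\]

The integer $l\le j_0k_0$ may depend on $x$. As in \cite{DS,Z}, we remove this dependence by taking powers. Let $l_0=(j_0k_0)!$ and $q=l_0/l$. Choose $S\in H^0(M,L^l)$ with $\|S\|=1$ and $|S(x)|^2\ge c_2$. By \eqref{holo}, $\|S^q\|^2\le(Ae^{ml})^{q-1}$. Hence
\[
\rho_{\omega,l_0}(x)\ge c_2^{\,q}(Ae^{ml})^{1-q}\ge c_3(m,A)>0,
\]
where $c_3$ is the minimum over the finitely many possible values of $l$.

This holds at every point of every member of $\mathcal P(m,A)$. Applying it to $(M,L^i,i\omega)$, we obtain $\rho_{\omega,il_0}\ge c_3\,i^m$ for all $i\ge1$. The theorem follows with $c=c_3\,l_0^{-m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fano}]
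By Myers' theorem the diameter of $M$ is less than $d=1+\pi\sqrt{(n-1)/R_0}$. Volume comparison gives $\Vol(B(x,1))\ge V_0\,d^{-n}$ for every $x\in M$. Now apply Theorem \ref{general} to $L=K_M^{-1}$.
\end{proof}

\end{document}
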